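\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\setlist[enumerate]{label=(\roman*),font=\normalfont}

\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphprop}[alphthm]{Proposition}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\newcommand{\CC}{\mathbb{C}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CB}{\mathcal{B}}\newcommand{\CD}{\mathcal{D}}
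\newcommand{\CH}{\mathcal{H}}\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}\newcommand{\CO}{\mathcal{O}}
\newcommand{\Cmax}{C^*_{\rm max}}\newcommand{\Cred}{C^*_{\rm red}}
\newcommand{\Cess}{C^*_{\rm ess}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Cartan pairs exhaust $E$-theory]{Every separable $C^*$-algebra is $E$-equivalent to a simple $C^*$-algebra with a Cartan subalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every separable $C^*$-algebra is $E$-equivalent to the reduced $C^*$-algebra of a twist over a minimal, topologically principal, Hausdorff \'etale groupoid whose maximal $C^*$-algebra is $KK$-contractible. Thus a Cartan subalgebra places no restriction on the $E$-theory class of a simple $C^*$-algebra, even when the Baum-Connes assembly map vanishes. To do this we realize MF algebras, stably, as ideals in strong limits of monomial representations of a free group. This rests on a strong convergence theorem for random permutations with biased unitary labels. We also show that the essential $C^*$-algebra of an amenable minimal groupoid with $KK$-contractible reduced algebra can lie in any prescribed class of the bootstrap category, and that the UCT problem is equivalent to its restriction to nuclear essential algebras of Fell bundles over type I algebras.
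\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Groupoid models are among the best sources of information on the bivariant $K$-theory of a $C^*$-algebra. Tu \cite{Tu} proved that the Baum-Connes assembly map of an amenable Hausdorff groupoid is an isomorphism, and that its $C^*$-algebra satisfies the Universal Coefficient Theorem (UCT) of \cite{RS}. Barlak and Li \cite{BL} extended the UCT to twisted \'etale groupoids, and hence to all separable nuclear $C^*$-algebras with a Cartan subalgebra. Conversely, every classifiable $C^*$-algebra has a Cartan subalgebra \cite{Li}. So the $KK$-classes of \emph{nuclear} Cartan pairs are exactly those of commutative $C^*$-algebras.

Mart\'inez \cite{M} has set up equivariant $E$-theory for Fell bundles of inverse semigroups. His framework covers Cartan pairs and non-Hausdorff groupoids, and leads to maps
\begin{equation}\label{eq:assembly}
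E^{\rm top}_\star \longrightarrow K_\star(\Cmax(G,\Sigma)) \longrightarrow K_\star(\Cred(G,\Sigma)) \longrightarrow K_\star(\Cess(G,\Sigma)).
\end{equation}
He leaves open when his assembly maps are isomorphisms. He also asks whether some separable nuclear $C^*$-algebra has no model as a Fell bundle over a type I algebra. Both questions concern how much a model of this kind constrains an algebra.

Assembly maps are known to fail to be bijective, for groupoids \cite{HLS,MS} and, by the recent preprints \cite{OAI}, for groups. These results exhibit particular classes in the kernel or cokernel. They do not determine which objects of $E$-theory come from groupoids. Our main theorem says that all of them do, already for simple Cartan pairs.

\begin{alphthm}[cf.\ Section \ref{sec:apps-cartan}]\label{thm:A}
Let $A$ be a separable $C^*$-algebra. There is a twist $\Sigma$ over a second countable, minimal, topologically principal, Hausdorff \'etale groupoid $G$ such that
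\begin{enumerate}
\item $\Cred(G,\Sigma)$ is $E$-equivalent to $A$; and
\item $\Cmax(G,\Sigma)$ is $KK$-contractible.
\end{enumerate}
In particular, $A$ is $E$-equivalent to a separable simple $C^*$-algebra with a Cartan subalgebra, and the assembly map of this Cartan pair is zero.
\end{alphthm}

Consequently, an $E$-invariant property that holds for all separable simple $C^*$-algebras with a Cartan subalgebra holds for all separable $C^*$-algebras. No $E$-theoretic weakening of the theorem of Barlak and Li survives the removal of nuclearity, and minimality does not repair the assembly map.

The difficulty is that the normalizers of a Cartan subalgebra act on each orbit by weighted permutations, while the generators of $A$ have no such structure. Call a unitary representation on $\ell^2(X)$ \emph{monomial} if it permutes the lines $\CC\delta_x$. Recall that a separable $C^*$-algebra is \emph{MF} if it embeds into $\prod_n M_{d_n}/\bigoplus_n M_{d_n}$ for some $d_n$.

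\begin{alphthm}[cf.\ Proposition \ref{prop:ideal} and Theorem \ref{thm:monomial}]\label{thm:B}
Let $C$ be a unital MF algebra generated by two unitaries. There are monomial representations $w_n$ of the free group $\FF_4$ on finite sets $X_n$, with girth tending to infinity, such that the $C^*$-algebra $T\subseteq \prod_n M_{X_n}/\bigoplus_n M_{X_n}$ they generate is an extension
\[
0\to \CK\otimes C\to T\to \Cred(\FF_4)\to 0 .
\]
\end{alphthm}

The ideal $\CK\otimes C$ takes the role that the Kazhdan projection has in \cite{HLS}. To prescribe it we use the \emph{free dilation} $\pi_a$ of a tuple of contractions $a=(a_1,\dots,a_k)$. This is an explicit perturbation of the regular representation of $\FF_k=\langle s_1,\dots,s_k\rangle$, see Definition \ref{def:dilation}.

\begin{alphthm}[cf.\ Section \ref{sec:random}]\label{thm:C}
Let $V_1,\dots,V_k$ be random unitaries in $M_d$ whose means $a_i=\EE V_i$ satisfy $\|a_i\|<1$. Let $\sigma_1,\dots,\sigma_k$ be uniform permutations of $\{1,\dots,N\}$, and let $V_i(x)$, $1\le x\le N$, be copies of $V_i$, all of these being independent. Define a representation of $\FF_k$ by
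\[
w_N(s_i)\coloneqq\sum_{x=1}^N e_{\sigma_i(x),x}\otimes V_i(x).
\]
Then $\|w_N(P)\|\to\|\pi_a(P)\|$ in probability, for every $P\in\CC\FF_k$.
\end{alphthm}

If the $V_i$ are monomial then so is $w_N$. But the mean of a random monomial matrix has absolute row sums at most $1$, which is a severe restriction in large dimension. We get around it by Gaussian second quantization. For unitary matrices $u_i$ and $0<r<1$, this produces means close to $ru_i\oplus b_i$ with $\|b_i\|\le r^3$. For a suitable $r$ the free dilation of $b$ is weakly contained in the regular representation, whereas that of $ru$ still remembers the $u_i$. So the unwanted summand leaves no trace in the limit.

The groupoid constructions behind Theorem \ref{thm:A} have two further, easier, consequences for nuclear algebras.

\begin{alphthm}[cf.\ Section \ref{sec:apps-ess}]\label{thm:D}
Let $A$ be a separable $C^*$-algebra satisfying the UCT. There is an amenable, minimal, topologically principal \'etale groupoid $G$ such that $\Cmax(G)=\Cred(G)$ is $KK$-contractible and $\Cess(G)$ is $KK$-equivalent to $A$.
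\end{alphthm}

So Tu's isomorphism theorem fails for every essential assembly map that factors through $K_\star(\Cmax(G))$, as the one in the diagram in the introduction of \cite{M} does. The second consequence answers the closing question of \cite{M} up to $KK$-equivalence.

\begin{alphprop}[cf.\ Section \ref{sec:apps-typeI}]\label{prop:E}
Every separable nuclear $C^*$-algebra is $KK$-equivalent to a nuclear algebra $\Cess(\CB)=C^*_{{\rm red},D_0}(\CB)$, where $\CB$ is a Fell bundle of a countable inverse semigroup over a separable type I $C^*$-algebra. Hence the UCT holds for all separable nuclear $C^*$-algebras if and only if it holds for these.
\end{alphprop}

\noindent\emph{Remark.} We do not settle the UCT problem, nor the question of \cite{M} up to isomorphism. By (ii), the algebras in Theorem \ref{thm:A} are not nuclear unless $A$ is $E$-contractible. We obtain equivalence in $E$-theory, rather than $KK$-theory, because one of our extensions need not be semisplit.

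\vspace{1.5mm}
\noindent\emph{Remark.} Several ingredients are due to others. Free dilations come from Pytlik and Szwarc \cite{PS,Sz} in the scalar case and from Bo\.zejko \cite{Bo} in general. Strong convergence of unlabelled random permutations is the theorem of Bordenave and Collins \cite{BC}. Our proof of Theorem \ref{thm:C} adapts the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}, including their treatment of proper powers. The new point there is that the first order term is the relative character of $\pi_a$. The threshold we exploit is the Kesten--Stigum threshold familiar from \cite{BLM}. Groupoids assembled from finite orbits appear in \cite{HLS,Wi,AFS}. Lastly, the passage to a minimal groupoid is a groupoid version of a construction of Kumjian \cite{Ku}.

\vspace{1.5mm}
Section \ref{sec:setup} fixes conventions, and Section \ref{sec:dilation} computes the $C^*$-algebra of a free dilation. Theorem \ref{thm:C} is proved in Section \ref{sec:random}, and Theorem \ref{thm:B} in Section \ref{sec:monomial}. Section \ref{sec:groupoids} turns monomial representations into minimal groupoids. The remaining results are deduced in Section \ref{sec:apps}.

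\section{Groupoids, Fell bundles and their algebras}\label{sec:setup}

Groupoids are second countable, locally compact and \'etale, with Hausdorff unit space. They need not be Hausdorff. A groupoid is \emph{topologically principal} if the units with trivial isotropy are dense. Given a twist $\Sigma$ and an open bisection $U$, we write $C_0(U;\Sigma)$ for the $C_0$-sections over $U$ of the associated line bundle. Fell bundles $\CB=(B_s)_{s\in S}$ are saturated, as in \cite{M}. We use the following known facts.

\begin{proposition}\label{prop:facts}
Let $(G,\Sigma)$ be a twisted groupoid.
\begin{enumerate}
\item \textup{(\cite{BE,BM})} A Fell bundle $\CB=(B_s)_{s\in S}$ over $C_0(Y)$ induces an action of $S$ on $Y$ and a twist over the groupoid of germs $S\ltimes Y$. The fiber $B_s$ is the space of sections over the bisection of $s$, and the bundle and the twisted groupoid have the same maximal $C^*$-algebra. In particular, $\Cmax(G,\Sigma)$ is universal for representations of the bundle $(C_0(U;\Sigma))_U$.
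\item \textup{(\cite{KM2})} An open invariant subset of $G^{(0)}$ gives a short exact sequence of maximal $C^*$-algebras.
\item \textup{(\cite{EP,KM})} If the unit $y$ has trivial isotropy, then evaluation at $y$ extends uniquely to a state of $\Cmax(G,\Sigma)$, whose GNS representation is the regular representation $\lambda_y$. If $Y'$ is a dense set of such units, then $\Cess(G,\Sigma)$ is the image of $\bigoplus_{y\in Y'}\lambda_y$, and it is simple when $G$ is minimal.
\item \textup{(\cite{Re,KM})} If $G$ is Hausdorff and topologically principal, then $\Cess(G,\Sigma)=\Cred(G,\Sigma)$, and $C_0(G^{(0)})$ is a Cartan subalgebra.
\end{enumerate}
\end{proposition}

$E$-theory has six-term sequences for all extensions $0\to I\to D\to Q\to0$ of separable $C^*$-algebras \cite{GHT}. So $D\to Q$ is an $E$-equivalence if $I$ is contractible, and $I\to D$ is one if $Q$ is contractible. For nuclear algebras $E$-equivalence and $KK$-equivalence agree.

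\section{Free dilations and their ideals}\label{sec:dilation}

Let $\lambda$ be the left regular representation of $\FF_k$. We call the elements $s_i^{\pm1}$ \emph{letters}, and write $x\le g$ if $x$ is an initial segment of the reduced word $g$. Given contractions $a_1,\dots,a_k$ on a Hilbert space $\CH$, put $\|a\|\coloneqq\max_i\|a_i\|$, $a_{s_i}\coloneqq a_i$ and $a_{s_i^{-1}}\coloneqq a_i^*$. For a reduced word $g=t_m\cdots t_1$ put $a_g\coloneqq a_{t_m}\cdots a_{t_1}$.

\begin{definition}[cf.\ \cite{PS,Bo}]\label{def:dilation}
The \emph{free dilation} of $a$ is the representation $\pi_a$ of $\FF_k$ on $\ell^2(\FF_k)\otimes\CH$ given, for each letter $t$, by
\begin{align*}
\pi_a(t)(\delta_1\otimes\xi)&=\delta_1\otimes a_t\xi+\delta_t\otimes(1-a_t^*a_t)^{1/2}\xi,\\
\pi_a(t)(\delta_{t^{-1}}\otimes\xi)&=\delta_1\otimes(1-a_ta_t^*)^{1/2}\xi-\delta_t\otimes a_t^*\xi,\\
\pi_a(t)(\delta_x\otimes\xi)&=\delta_{tx}\otimes\xi\qquad\text{for }x\neq 1,t^{-1}.
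\end{align*}
\end{definition}

The first two lines form the usual unitary dilation matrix of $a_t$. Hence $\pi_a(t)$ is unitary, with inverse $\pi_a(t^{-1})$. The map $a\mapsto\pi_a(g)$ is norm continuous and respects direct sums, and $\pi_0=\lambda\otimes1$. We view operators on $\ell^2(\FF_k)\otimes\CH$ as matrices indexed by $\FF_k$.

\begin{lemma}\label{lem:dilation}
Let $P\in\CC\FF_k$ and $g,x,y\in\FF_k$.
\begin{enumerate}
\item The matrix $\pi_a(P)-\lambda(P)\otimes1$ has finitely many non-zero entries, and $\|\lambda(P)\|\le\|\pi_a(P)\|$.
\item We have $\pi_a(g)_{1,1}=a_g$. If $|g|>|x|+|y|$, then $\|\pi_a(g)_{y,x}\|\le\|a\|^{|g|-|x|-|y|}$.
\item If $\|a\|<(2k-1)^{-1/2}$, then $\|\pi_a(P)\|=\|\lambda(P)\|$.
\item If $\|a\|<1$, then the subspace $\delta_1\otimes\CH$ is cyclic.
\item If $\dim\CH<\infty$, then $g\mapsto\Tr(\pi_a(g)-\lambda(g)\otimes1)$ is a class function. It equals $\Tr a_g$ on cyclically reduced $g\neq1$.
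\end{enumerate}
\end{lemma}

\begin{proof}
The first claim in (i) is clear. For the second, test on far away right translates of finitely supported vectors.

Let $g=t_m\cdots t_1$ be reduced. The entry $\pi_a(g)_{y,x}$ is a sum over paths from $x$ to $y$ whose $j$-th step is a transition allowed for $\pi_a(t_j)$. Such a step either shortens the word, or stays at $1$, or is \emph{outgoing}, meaning that it produces a word beginning with $t_j$. Since $g$ is reduced, all steps after an outgoing one are outgoing and lengthen the word.

If $m>|x|+|y|$, a path must therefore descend from $x$ to $1$, wait there for $m-|x|-|y|$ steps, and ascend to $y$. There is one such path if $x\le g^{-1}$ and $y\le g$, and none otherwise. This proves (ii). Under the hypothesis of (iii), the vectors $\delta_x\otimes\xi$ thus have square summable coefficients, so each of them generates a subrepresentation of $\lambda$. Item (iv) follows by induction on $|g|$, because $\pi_a(g)(\delta_1\otimes\xi)$ equals $\delta_g\otimes(1-a_{t_1}^*a_{t_1})^{1/2}\xi$ plus terms supported on shorter words.

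For (v), write $\Delta_g=\pi_a(g)-\lambda(g)\otimes 1$. Then $\Delta_{gh}=\Delta_g\pi_a(h)+\lambda(g)\Delta_h$ and $\Delta_{hg}=\pi_a(h)\Delta_g+\Delta_h\lambda(g)$ have the same trace. Now let $g\ne1$ be cyclically reduced, and consider a path from $x$ to $x$. If some step is outgoing, then $x$ begins with $t_m\neq t_1^{-1}$. Then every step lengthens the word, which is absurd. So no step is outgoing, and the path is constant at $1$.
\end{proof}

For the rest of this section let $k=4$, $r\coloneqq2/3$ and $\beta\coloneqq\sqrt{1-r^2}$. The value of $r$ is chosen so that
\begin{equation}\label{eq:threshold}
r>3^{-1/2}\quad\text{and}\quad r^3<7^{-1/2}.
\end{equation}
Let $\pi_r$ be the free dilation of the scalar tuple $(r,r,r,r)$. Put $c_1\coloneqq1$, and $c_x\coloneqq r^{|x|}/\beta$ for $x\neq1$. The description of paths above gives, for $|g|>|x|+|y|$,
\begin{equation}\label{eq:entries}
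\pi_r(g)_{y,x}=\begin{cases}r^{|g|}/(c_xc_y)&\text{if }x\le g^{-1}\text{ and }y\le g,\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $C$ be a unital $C^*$-algebra generated by unitaries $u_3,u_4$, and put $u_1=u_2=1$. We also write $u$ for the representation $g\mapsto u_g$. The unitary $\delta_x\otimes\xi\mapsto\delta_x\otimes u_x\xi$ conjugates $\pi_{ru}$ into $\pi_r\otimes u$, as one checks on the three lines of Definition \ref{def:dilation}. Let $T(u)\subseteq\CL(\ell^2\FF_4)\otimes_{\min}C$ be the $C^*$-algebra generated by $\pi_r\otimes u$.

\begin{proposition}\label{prop:ideal}
There is an infinite dimensional closed subspace $L\subseteq\ell^2(\FF_4)$, independent of $u$, such that the canonical surjection $T(u)\to\Cred(\FF_4)$ has kernel $\CK(L)\otimes C$.
\end{proposition}

\begin{proof}
The surjection exists by Lemma \ref{lem:dilation}(i). Its kernel $J$ is the image of $\ker\lambda\subseteq C^*(\FF_4)$. The representations $\pi_r\otimes u$ and $\lambda\otimes u$ agree modulo $\CK\otimes C$, and the latter is a multiple of $\lambda$. Hence $J\subseteq\CK\otimes C$.

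For $x\in\FF_4$ let
\[
\eta_x\coloneqq c_x\delta_x-\sum_{x\le x',\,|x'|=|x|+1}c_{x'}\delta_{x'},\qquad\text{and let}\qquad L\coloneqq\{\eta_x:x\in\FF_4\}^\perp .
\]
By \eqref{eq:entries}, $\langle\pi_r(g)\eta_x,\delta_y\rangle=0$ whenever $|g|>|x|+|y|+1$. So the positive definite function of any vector $\eta_x\otimes\xi$ is finitely supported, and this vector is annihilated by $\ker\lambda$. Therefore $J\subseteq\CK(L)\otimes C$.

Next we find a rank one projection in $J$. Let $\Delta=s_1+s_1^{-1}+s_2+s_2^{-1}$, so that $\|\lambda(\Delta)\|=2\sqrt3<7/2$. We solve $\pi_r(\Delta)\zeta=\frac72\zeta$. Outside $\FF_2=\langle s_1,s_2\rangle$ the operator acts as $\lambda(\Delta)$, so $\zeta$ is supported in $\FF_2$. At words of length at least $2$ the equation is the eigenvalue equation of the $4$-regular tree. On the words ending in the letter $t$ it is solved by $\zeta(x)=2^{1-|x|}\zeta(t)$. This is the only square summable solution with given $\zeta(t)$, because compressions of $\lambda(\Delta)$ have norm less than $7/2$. The remaining equations are
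\[
\tfrac72\zeta(t)=\beta\zeta(1)-r\zeta(t^{-1})+\tfrac32\zeta(t),\qquad \tfrac72\zeta(1)=4r\zeta(1)+\beta\sum_t\zeta(t),
\]
where $t$ runs through the four letters of $\FF_2$. The first ones say that $\zeta(t)=\frac38\beta\zeta(1)$. The last one then holds, since $\frac83+\frac32\cdot\frac59=\frac72$.

So $7/2$ is a simple eigenvalue. It is isolated, as $\pi_r(\Delta)-\lambda(\Delta)$ has finite rank. Normalize $\zeta(1)=1$, and let $p$ be the projection onto $\CC\zeta$. Since $u_1=u_2=1$, functional calculus gives $p\otimes1\in J$. For $t\in\{s_3,s_4\}$ we have $\langle\pi_r(t)\zeta,\zeta\rangle=r\neq0$, so compressing $\pi_r(t)\otimes u_t$ shows that $p\otimes u_t\in J$. Hence $p\otimes C\subseteq J$, and $\pi_r(g)p\,\pi_r(h)\otimes C\subseteq J$ for all $g,h$. In particular $\pi_r(\FF_4)\zeta\subseteq L$. It remains to show that these vectors span a dense subspace of $L$.

Given $x\ne1$, choose $t\in\{s_3,s_4\}$ such that $xt$ is reduced, and put $\zeta_x\coloneqq r^{-|x|-1}\pi_r(xt)\zeta$. No cancellation occurs when the letters of $xt$ are applied, so
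\[
\zeta_x=\sum_{y\le xt}c_y^{-1}\delta_y+r^{-|x|-1}\sum_{y\neq1}\zeta(y)\delta_{xty},\qquad \|\zeta_x\|=\frac{\|\zeta\|}{r\beta c_x}.
\]
For $\xi\in L$ let $\xi_n\coloneqq\sum_{|x|=n}c_x\xi(x)\zeta_x$. If $|y|\le n$, the definition of $L$ gives
\[
\xi_n(y)=c_y^{-1}\sum_{y\le x,\,|x|=n}c_x\xi(x)=\xi(y).
\]
On words of length greater than $n$ the summands of $\xi_n$ have disjoint supports. So that part of $\xi_n$ has squared norm at most $(\|\zeta\|/r\beta)^2\sum_{|x|=n}|\xi(x)|^2$, which tends to $0$. Thus $\xi_n\to\xi$. Finally, the $\zeta_x$ with $|x|=n$ are linearly independent, so $\dim L=\infty$.
\end{proof}

\section{Random permutations with biased labels}\label{sec:random}

This section proves Theorem \ref{thm:C}, whose notation we keep. Fix a self-adjoint $P\in\CC\FF_k$ supported in the ball $B$ of radius $R\geq1$, and put $K\coloneqq\sum_g|P(g)|$. We write $P^p(g)$ for the coefficient of $g$ in $P^p$. A \emph{proper power} is an element $v^j$ with $v\ne1$ and $j\ge2$. Implicit constants may depend on $k$, $d$ and $P$.

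\begin{lemma}[cf.\ \cite{CGTV}]\label{lem:powers}
For all $p\ge1$,
\[
\sum_{g\text{ a proper power}}|P^p(g)|\le Rp\,(p+1)^5|B|^{10}\|\lambda(P)\|^p .
\]
\end{lemma}

\begin{proof}
The matrix $M(x,y)\coloneqq P(x^{-1}y)$ has norm $\rho\coloneqq\|\lambda(P)\|$. The coefficient $P^p(g)=M^p(1,g)$ is a weighted sum over walks from $1$ to $g$ with steps of length at most $R$. Let $Q$ be the projection onto $\ell^2(\FF_k\setminus B)$. For $b\in B$, the entry $(QM)^t(x,b)$ is the total weight of the walks from $x$ that first enter $B$ at time $t$, and do so at $b$. Put
\[
\varphi_t(v)\coloneqq\sum_{b,b'\in B}|(QM)^t(v^{-1}b',b)|,\qquad\text{so that}\quad\|\varphi_t\|_2\le|B|^2\rho^t .
\]

Suppose that $g=g_1\cdots g_5$ without cancellation, and let $y_i=g_1\cdots g_i$ and $y_0=1$. A point of $y_{i-1}B$ either lies in $y_iB$, or its geodesic to $g$ in the Cayley tree passes through $y_i$. Hence every walk from $1$ to $g$ visits $y_1B,\dots,y_5B$ in this order. Cutting it at the successive first visits gives
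\[
|P^p(g)|\le\sum_{t_1+\dots+t_6=p}\varphi_{t_1}(g_1)\cdots\varphi_{t_5}(g_5)\,\rho^{t_6}.
\]
A proper power in the support of $P^p$ can be written without cancellation as $h\cdot v\cdot v\cdot v^{j-2}\cdot h^{-1}$, where $2\le j\le Rp$. Bound the factor at $v^{j-2}$ by $\|\varphi_{t_4}\|_2$, and sum over $h$ and over $v$ with the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:expansion}
There are compactly supported distributions $\nu_0,\nu_1$ on $\RR$ such that, for every smooth $h$,
\[
\EE\Tr h(w_N(P))=N\nu_0(h)+\nu_1(h)+O_h(1/N).
\]
Both are supported in $[-\|\pi_a(P)\|,\|\pi_a(P)\|]$.
\end{lemma}

\begin{proof}
\emph{Step 1: words.} Let $1\le|g|\le\ell\le N$. The trace of $w_N(g)$ is a sum over the fixed points of the permutation $\sigma(g)$. The trajectory of a fixed point spans a pointed graph $\Theta$, say with $v$ vertices and $e_i$ edges labelled $s_i$. Put $e=\sum_ie_i$. Then $v\le e\le\ell$, because $\Theta$ is connected and contains a cycle. Grouping the trajectories according to $\Theta$ gives
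\begin{equation}\label{eq:words}
\EE\Tr w_N(g)=\sum_\Theta c_\Theta\frac{(N)_v}{\prod_i(N)_{e_i}},
\end{equation}
where $(N)_v=N(N-1)\cdots(N-v+1)$. Here $c_\Theta$ is the expected trace of the product of the labels along the trajectory. It does not depend on $N$, and $|c_\Theta|\le d$.

As $N\to\infty$, \eqref{eq:words} tends to the sum $\nu(g)$ of the $c_\Theta$ with $e=v$. Put $\nu(1)=0$. Then $\nu$ is a class function. If $g$ is cyclically reduced, every vertex of $\Theta$ has degree at least $2$. So $e=v$ means that $\Theta$ is a cycle, which the trajectory traverses $j$ times for some $j$ such that $g$ is a $j$-th power. For $j=1$ the labels met are independent, and $c_\Theta=\Tr a_g$. By Lemma \ref{lem:dilation}(v) we get, for all $g$,
\begin{equation}\label{eq:first-order}
\nu(g)=\Tr(\pi_a(g)-\lambda(g)\otimes1)+\varepsilon(g),
\end{equation}
where $|\varepsilon(g)|\le d|g|$, and $\varepsilon(g)=0$ unless $g$ is a proper power.

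\emph{Step 2: polynomials.} Let $h$ be a real polynomial of degree at most $n$, where $n\ge1$. Let $\|h\|$ be its supremum norm on $[-K,K]$, and put $\ell=Rn$. By \eqref{eq:words} there is a rational function $\Psi=f/q$ with
\[
\Psi(1/N)=N^{-1}\EE\Tr h(w_N(P))\quad\text{for }N\ge\ell,
\]
where $q(t)=\prod_{j<\ell}(1-jt)^k$ and $f$ is a polynomial of degree at most $m\coloneqq(k+1)\ell$. Put $\nu_0(h)\coloneqq\Psi(0)$ and $\nu_1(h)\coloneqq\Psi'(0)$. Then $\nu_0$ is $d$ times the spectral measure of $\lambda(P)$ at $\delta_1$, and $\nu_1(h)=\sum_gh(P)(g)\,\nu(g)$.

We have $|f(1/N)|\le d\|h\|$ for $N\ge\ell$. Let $N_0=4m^2$. On $I=[0,1/N_0]$, Markov's inequality reads $\sup_I|f'|\le2m^2N_0\sup_I|f|$. Every point of $I$ is within $N_0^{-2}$ of some $1/N\in I$, so $\sup_I|f|\le d\|h\|+\frac12\sup_I|f|$. Therefore $f$, $f'$ and $f''$ are $O(\|h\|)$, $O(n^4\|h\|)$ and $O(n^8\|h\|)$ on $I$. On $I$ we also have $q\ge1/2$, $q'=O(n^2)$ and $q''=O(n^4)$. Taylor's formula now gives
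\begin{equation}\label{eq:master}
\nu_1(h)=O(n^4\|h\|),\qquad \EE\Tr h(w_N(P))-N\nu_0(h)-\nu_1(h)=O(n^8\|h\|/N)
\end{equation}
for $N\ge N_0$. For $N<N_0=O(n^2)$ the second estimate holds term by term.

\emph{Step 3: smooth functions.} The Chebyshev coefficients on $[-K,K]$ of a smooth function decay faster than any power, with bounds given by its $C^j$-norms. So \eqref{eq:master} shows that $\nu_1$ extends to a distribution supported in $[-K,K]$, and that the stated expansion holds for smooth $h$.

\emph{Step 4: the support.} Put $\rho=\|\pi_a(P)\|$, and recall that $\|\lambda(P)\|\le\rho$. This deals with $\nu_0$. A telescoping sum gives
\[
|\Tr(\pi_a(P)^p-\lambda(P)^p\otimes1)|\le p\,\rho^{p-1}\|\pi_a(P)-\lambda(P)\otimes1\|_1 .
\]
Together with \eqref{eq:first-order} and Lemma \ref{lem:powers}, this shows that $|\nu_1(x^p)|$ is at most $\rho^p$ times a polynomial in $p$. The Fourier transform of $\nu_1$ thus has exponential type at most $\rho$. By the Paley--Wiener--Schwartz theorem, $\nu_1$ is supported in $[-\rho,\rho]$.
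\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By the $C^*$-identity we may assume that $P$ is self-adjoint. Let $\rho=\|\pi_a(P)\|$ and $\epsilon>0$. Choose a smooth $h\ge0$ that vanishes near $[-\rho,\rho]$ and equals $1$ outside $(-\rho-\epsilon,\rho+\epsilon)$. By Lemma \ref{lem:expansion},
\[
\mathbb{P}(\|w_N(P)\|\ge\rho+\epsilon)\le\EE\Tr h(w_N(P))=O(1/N).
\]

For the lower bound, let $\iota_N\colon\CC^d\to\CC^N\otimes\CC^d$ tensor with the constant unit vector. Then $\iota_N^*w_N(g)\iota_N$ is the average over $x$ of the product of the labels along the trajectory of $x$ under $g$. The expected number of trajectories that revisit a vertex is $O_g(1)$. Given the permutations, the product along any other trajectory has mean $a_g$, and each trajectory shares an edge with only $O_g(1)$ others. By Chebyshev's inequality, $\iota_N^*w_N(g)\iota_N\to a_g=\pi_a(g)_{1,1}$ in probability.

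Let $\eta=\sum_j\pi_a(g_j)(\delta_1\otimes\xi_j)$ be a finite sum, and let $\eta_N=\sum_jw_N(g_j)\iota_N\xi_j$. It follows that $\|\eta_N\|\to\|\eta\|$ and $\|w_N(P)\eta_N\|\to\|\pi_a(P)\eta\|$ in probability. Such $\eta$ are dense by Lemma \ref{lem:dilation}(iv).
\end{proof}

\section{Monomial models for MF algebras}\label{sec:monomial}

We return to $k=4$ and $r=2/3$. The next lemma replaces arbitrary unitary matrices by means of monomial ones.

\begin{lemma}\label{lem:gauss}
Let $u_1,\dots,u_4\in M_d$ be unitaries, $F\subseteq\CC\FF_4$ finite and $\epsilon>0$. There are a finite set $Y$ and random monomial unitaries $V_1,\dots,V_4$ on $\ell^2(Y)$ whose means $a_i$ satisfy $\|a\|\le r$ and
\[
\big|\,\|\pi_a(P)\|-\|\pi_{ru}(P)\|\,\big|<\epsilon\qquad\text{for all }P\in F.
\]
\end{lemma}

\begin{proof}
Let $\gamma$ be the standard Gaussian measure on $\CC^d$. On $L^2(\gamma)$ consider
\[
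(O_if)(z)\coloneqq\int f(ru_i^*z+\beta z')\,d\gamma(z').
\]
These operators preserve positivity, and $O_i1=O_i^*1=1$. By Mehler's formula, $O_i$ acts on the $n$-th Wiener chaos as $r^n$ times a unitary. Each chaos is finite dimensional, so $O_i$ is compact.

The subspace $\CH\coloneqq\{f: f(\omega z)=\bar\omega f(z)\text{ for all }\omega\in\TT\}$ reduces the $O_i$ and the chaos projections. It consists of odd functions. Its intersection with the first chaos is the space of antilinear forms, on which $O_i$ acts as $ru_i$. Thus $O_i|_\CH=ru_i\oplus b_i$ with $\|b_i\|\le r^3$. By \eqref{eq:threshold} and Lemma \ref{lem:dilation}(i) and (iii),
\[
\|\pi_{O|_\CH}(P)\|=\max\{\|\pi_{ru}(P)\|,\|\lambda(P)\|\}=\|\pi_{ru}(P)\| .
\]

Partition $\CC^d$ into finitely many $\TT$-invariant sets $(E_y)_{y\in Y}$ of equal measure. The functions $e_y(z)\coloneqq|Y|^{1/2}\,1_{E_y}(z)\,\bar z_1/|z_1|$ are orthonormal in $\CH$. Let $a_i$ be the compression of $O_i$ to their span. Along a refining sequence of partitions generating the Borel sets of $\CC^d/\TT$, these spans increase to a dense subspace of $\CH$. By compactness, $a_i\oplus0\to O_i|_\CH$ in norm. So the required inequality holds for a fine enough partition.

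Finally,
\[
|a_i(y,y')|\le m_i(y,y')\coloneqq|Y|\,\langle O_i1_{E_{y'}},1_{E_y}\rangle,
\]
and $m_i$ is a doubly stochastic matrix. By Birkhoff's theorem, $m_i$ is the mean of a random permutation matrix. Multiply its $(y,y')$-entry by an independent random phase with mean $a_i(y,y')/m_i(y,y')$, whenever the denominator is non-zero. This defines $V_i$.
\end{proof}

A monomial representation of $\Gamma$ on $\ell^2(X)$ has an underlying action on $X$. We say that a sequence of them has \emph{girth tending to infinity} if each $g\ne1$ has a fixed point in only finitely many of these actions.

\begin{theorem}\label{thm:monomial}
Let $C$ and $u$ be as in Proposition \ref{prop:ideal}, and assume that $C$ is MF. There are monomial representations $w_n$ of $\FF_4$ on finite sets, with girth tending to infinity, such that
\[
\limsup_n\|w_n(P)\|=\|(\pi_r\otimes u)(P)\|\qquad\text{for all }P\in\CC\FF_4 .
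\]
\end{theorem}

\begin{proof}
Embed $C$ unitally into $\prod M_{d_n}/\bigoplus M_{d_n}$, and lift the $u_i$ to sequences of unitaries $u_i^{(n)}$. The embedding induces a $*$-homomorphism
\[
\Cred(\FF_4)\otimes1+\CK\otimes C\longrightarrow\textstyle\prod_n\CL(\ell^2\FF_4\otimes\CC^{d_n})\big/\bigoplus_n\CL(\ell^2\FF_4\otimes\CC^{d_n}),
\]
which sends $\lambda(g)\otimes 1$ to $(\lambda(g)\otimes1)_n$. It is injective on the essential ideal $\CK\otimes C$, and hence isometric. It sends $\pi_{ru}(P)$ to $(\pi_{ru^{(n)}}(P))_n$, so
\[
\limsup_n\|\pi_{ru^{(n)}}(P)\|=\|\pi_{ru}(P)\|=\|(\pi_r\otimes u)(P)\| .
\]

Let $(P_j)_j$ be an $\ell^1$-dense sequence in $\CC\FF_4$, and fix $n$. Apply Lemma \ref{lem:gauss} to $u^{(n)}$, and then Theorem \ref{thm:C}. We obtain random monomial representations on $\{1,\dots,N\}\times Y$. With probability tending to $1$ as $N\to\infty$, their norms at $P_1,\dots,P_n$ are within $1/n$ of those of $\pi_{ru^{(n)}}$.

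The numbers of cycles of lengths $1,\dots,n$ in the Schreier graph of $\sigma_1,\dots,\sigma_4$ converge jointly to independent Poisson variables \cite{DJPP}. So, with probability bounded away from $0$, no $g$ with $1\le|g|\le n$ has a fixed point. For large $N$ some outcome has both properties, and we take it as $w_n$.
\end{proof}

Theorem \ref{thm:B} follows from Theorem \ref{thm:monomial} and Proposition \ref{prop:ideal}.

\section{From monomial representations to minimal groupoids}\label{sec:groupoids}

\subsection{Cancelling the maximal algebra}
Let $\Gamma$ be a countable group. For $i=0,1$, let $(w_{i,n})_{n\in\NN}$ be monomial representations of $\Gamma$ on non-empty finite sets $X_{i,n}$. Let $T_i$ be the Hausdorff completion of $\CC\Gamma$ for the seminorm $\|P\|_{(i)}\coloneqq\limsup_n\|w_{i,n}(P)\|$. Assume that $\|\cdot\|_{(0)}\le\|\cdot\|_{(1)}$, and let $J$ be the kernel of $T_1\to T_0$.

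\begin{proposition}\label{prop:cancel}
There is a topologically principal twisted groupoid $(H,\Sigma)$ such that $\Cmax(H,\Sigma)$ is $KK$-contractible and $\Cess(H,\Sigma)$ is $E$-equivalent to $C_0(\RR)\otimes J$. Moreover:
\begin{enumerate}
\item $H$ is Hausdorff if both sequences have girth tending to infinity;
\item $\Sigma$ is trivial if all $w_{i,n}$ are permutation representations; and
\item $\Cmax(H,\Sigma)$ is nuclear if $\Gamma$ is amenable.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $W_0\coloneqq(0,1)\times(0,1]$ and $W_1\coloneqq(0,1]\times\{1\}$. Both $C_0(W_0)$ and $C_0(W_1)$ are contractible. Let $X_i=\bigsqcup_nX_{i,n}$, let $X^+$ be the one-point compactification of $X_0\sqcup X_1$, and set
\[
Z\coloneqq\big(W_0\times(X_0\cup\{\infty\})\big)\cup(W_1\times X_1)\subseteq(0,1]^2\times X^+ .
\]
In coordinates $(s,t,x)$, this is the intersection of the closed set $\{t=1\text{ or }x\notin X_1\}$ with the open set $\{s<1\text{ or }x\in X_1\}$. So $Z$ is locally compact. The group $\Gamma$ acts on $Z$ through the last coordinate, and the open invariant subset $U=\{x\ne\infty\}$ is dense.

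Represent $C_0(Z)$ diagonally in $\prod_{i,n}C_b(W_i,M_{X_{i,n}})$, where it is normalized by the unitaries $w(g)\coloneqq(w_{i,n}(g))_{i,n}$. Consider the inverse monoid
\[
S\coloneqq\Gamma\sqcup\textstyle\bigsqcup_{i,n}(X_{i,n}\times X_{i,n})\sqcup\{0\},
\]
in which pairs multiply like matrix units and $g(x,y)h=(gx,h^{-1}y)$. The subspaces $B_g=C_0(Z)w(g)$, $B_{(x,y)}=C_0(Z)e_{x,y}$ and $B_0=0$ form a Fell bundle over $C_0(Z)$. Let $(H,\Sigma)$ be its twisted groupoid.

Over $U$, the groupoid $H$ is the disjoint union of the principal groupoids $W_i\times X_{i,n}\times X_{i,n}$. Over $Z\setminus U$ it is the group bundle $W_0\times\Gamma$. The twist is trivial on each of these two parts, and it is globally trivial in case (ii). The germ of $g\neq1$ at a point of $Z\setminus U$ can be a limit of units only if $g$ has fixed points in infinitely many $X_{i,n}$. This gives (i).

Let $I\coloneqq\bigoplus_{i,n}C_0(W_i,M_{X_{i,n}})$, which is contractible. By Proposition \ref{prop:facts}(ii) there is an extension
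\[
0\to I\to\Cmax(H,\Sigma)\to C_0(W_0)\otimes C^*(\Gamma)\to0 .
\]
Functions in $C_0(W_0)$, extended by zero to $(0,1]^2$, pull back to $\Gamma$-invariant functions in $C_0(Z)$. Hence $f\otimes g\mapsto fw(g)$ splits the extension. So $\Cmax(H,\Sigma)$ is $KK$-contractible, and (iii) holds.

By Proposition \ref{prop:facts}(iii), $D\coloneqq\Cess(H,\Sigma)$ is the closed span of the $B_s$ in the product above. Let $b=\sum_gf_g\otimes g\in C_c(W_0)\odot\CC\Gamma$. Since the $f_g$ are uniformly continuous, the image of $b$ in $D/I$ has norm
\[
\max\Big\{\sup_{(s,t)\in W_0}\|b(s,t)\|_{(0)},\ \sup_{0<s<1}\|b(s,1)\|_{(1)}\Big\}.
\]
Such images are dense, so $D/I\cong C_0(W_0,T_1)/C_0((0,1)^2,J)$. This algebra has the ideal $C_0((0,1),J)$, with contractible quotient $C_0(W_0,T_0)$. Thus $D$, $D/I$ and $C_0((0,1),J)$ are $E$-equivalent.
\end{proof}

\subsection{Making the groupoid minimal}
We now apply Kumjian's construction \cite{Ku} to the maximal and essential algebras simultaneously.

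\begin{proposition}\label{prop:minimal}
Let $(H,\Sigma_H)$ be a non-empty, topologically principal twisted groupoid. There is a minimal, topologically principal twisted groupoid $(G,\Sigma)$ with $KK$-equivalences
\[
\Cmax(H,\Sigma_H)\to\Cmax(G,\Sigma)\quad\text{and}\quad\Cess(H,\Sigma_H)\to\Cess(G,\Sigma).
\]
Each of the following properties passes from $H$ to $G$: being Hausdorff, having trivial twist, and having nuclear maximal $C^*$-algebra.
\end{proposition}

\begin{proof}
Write $Z=H^{(0)}$, $D_{\max}=\Cmax(H,\Sigma_H)$ and $D=\Cess(H,\Sigma_H)$. Choose a countable dense invariant set $Z'\subseteq Z$ of units with trivial isotropy. Let $\Omega\coloneqq\NN\times Z'$, and let $z(\omega)$ be the second coordinate of $\omega\in\Omega$. An open bisection $U$ of $H$ acts partially on $\Omega$ through this coordinate.

Infinitely many copies of the regular representations at the orbits in $Z'$ form a representation $\rho$ of $D_{\max}$ on $\ell^2(\Omega)$. Its image is $D$, and contains no non-zero compact operator. For $a\in C_0(U;\Sigma_H)$, the vector $\rho(a)\delta_\omega$ is a multiple of $\delta_{U\omega}$, and it is zero if $U\omega$ is undefined.

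Let $\CO_{\max}$ and $\CO$ be the Toeplitz--Pimsner algebras of the correspondences $\ell^2(\Omega)\otimes D_{\max}$ and $\ell^2(\Omega)\otimes D$, with left actions $\rho\otimes1$. The inclusions $D_{\max}\subseteq\CO_{\max}$ and $D\subseteq\CO$ are $KK$-equivalences by \cite[Theorem 4.4]{Pi}, whose proof does not use injectivity of the left action. If $D_{\max}$ is nuclear then so is $\CO_{\max}$, see \cite{Ka}. It thus suffices to find a suitable $(G,\Sigma)$ with $\Cmax(G,\Sigma)=\CO_{\max}$ and $\Cess(G,\Sigma)=\CO$.

On the Fock module $\bigoplus_{n\geq0}\ell^2(\Omega^n)\otimes D_{\max}$ we have creation isometries $v_\omega$ with orthogonal ranges. They satisfy
\begin{equation}\label{eq:toeplitz}
av_\omega=\sum_{\omega'}\rho(a)_{\omega',\omega}\,v_{\omega'}\qquad\text{for }a\in D_{\max}.
\end{equation}
The algebra $\CO_{\max}$ is the closed span of the $v_\mu av_\nu^*$, where $a\in D_{\max}$ and $\mu,\nu$ lie in the set $\Omega^*$ of finite words.

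\emph{Step 1: the unit space.} Let $Y\coloneqq(\Omega^*\times Z)\sqcup\Omega^\NN$. We write its elements as words $\omega_1\cdots\omega_nz$ or $\omega_1\omega_2\cdots$. Define $\alpha\colon Y\to Z$ by $\alpha(z)=z$ and $\alpha(\omega y)=z(\omega)$. For $f\in C_0(Z)$ let $f_\mu(\mu y)\coloneqq f(\alpha(y))$, and let $f_\mu$ vanish outside $\mu Y$. Give $Y$ the weakest topology making all $f_\mu$ continuous.

The operator $v_\mu fv_\mu^*$ acts on the Fock module as the function $f_\mu$ on $\Omega^*\times Z$. These operators densely span a commutative $C^*$-algebra $\CD$, whose characters are the non-zero limits of evaluations at points $y_j\in\Omega^*\times Z$. After passing to a subsequence, there are two possibilities. Either all prefixes of $y_j$ stabilize, and the limit is evaluation at an infinite word. Or $y_j=\mu y_j'$, where the $y_j'$ all lie in $Z$ or have pairwise distinct first letters. In the second case, if $\alpha(y_j')\to z$, the limit is evaluation at $\mu z$. If $\alpha(y_j')\to\infty$, the limit is zero for empty $\mu$, and is evaluation at $\mu'z(\omega)$ for $\mu=\mu'\omega$. Every point of $Y$ arises in this way, and the $f_\mu$ separate points. Hence $\CD=C_0(Y)$.

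Every non-empty open subset of $Y$ contains a cylinder $\mu Y$. Near an infinite word, take a long prefix. Near $\nu z$, take $\mu=\nu\omega$, with $z(\omega)$ close to $z$ and $\omega$ outside a suitable finite set.

\emph{Step 2: the groupoid.} Let $S$ consist of $0$ and the triples $(\mu,U,\nu)$, where $\mu,\nu\in\Omega^*$ and $U$ is a non-empty open bisection of $H$. As in \cite{EPa}, this is an inverse semigroup, with $(\mu,U,\nu)^*=(\nu,U^{-1},\mu)$ and
\[
(\mu,U,\nu)(\nu,U',\nu')=(\mu,UU',\nu'),\qquad(\mu,U,\nu)(\nu\omega\kappa,U',\nu')=(\mu(U\omega)\kappa,U',\nu').
\]
Products not defined by these rules or their adjoints are $0$. For $s=(\mu,U,\nu)$ put $N_s\coloneqq v_\mu C_0(U;\Sigma_H)v_\nu^*$, and put $N_0=0$. By \eqref{eq:toeplitz}, $N_s^*=N_{s^*}$, and $N_sN_t$ spans a dense subspace of $N_{st}$. The $N_e$ with $e$ idempotent densely span $\CD$. So the closed spans $B_s$ of $N_s\CD$ form a Fell bundle $\CB$ over $C_0(Y)$. Let $(G,\Sigma)$ be its twisted groupoid.

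The triple $(\mu,U,\nu)$ acts by $\nu y\mapsto\mu(Uy)$ whenever $\alpha(y)$ lies in the source of $U$, where $U$ moves the first entry of $y$. Every orbit meets every cylinder, so $G$ is minimal. If $\Sigma_H$ is trivial, then the positive functions in the spaces $C_0(U)$ trivialize $\Sigma$.

Since $Z'$ has trivial isotropy, the multiplication rules show that the germ of $(\mu,U,\nu)$ at $\nu y$ is a unit exactly when $\mu=\nu$ and $\alpha(y)\in U\cap Z$. If $H$ is Hausdorff, this is a closed condition on $y$ in the domain, because $\alpha$ is continuous. Then $G^{(0)}$ is closed in $G$, and $G$ is Hausdorff.

\emph{Step 3: the maximal algebra.} The inclusions $B_s\subseteq\CO_{\max}$ induce a map $\Cmax(\CB)\to\CO_{\max}$. Conversely, write $[b]$ for the image in $\Cmax(\CB)$ of $b\in B_s$. By Proposition \ref{prop:facts}(i), the spaces $N_{(\emptyset,U,\emptyset)}$ give a $*$-homomorphism $\phi\colon D_{\max}\to\Cmax(\CB)$. For $f,f'\in C_0(Z)$ we have $[v_\omega f]^*[v_{\omega'}f']=\delta_{\omega,\omega'}\phi(\bar ff')$. So the map
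\[
\delta_\omega\otimes fa\mapsto[v_\omega f]\,\phi(a),\qquad f\in C_0(Z),\ a\in D_{\max},
\]
is well defined and respects inner products. It respects the left action, because for $a\in C_0(U;\Sigma_H)$ equation \eqref{eq:toeplitz}, multiplied by $f$, is a relation in $\CB$. This Toeplitz representation induces a map $\CO_{\max}\to\Cmax(\CB)$. The two maps are mutually inverse on generators, so $\Cmax(G,\Sigma)\cong\CO_{\max}$.

\emph{Step 4: the essential algebra.} Choose $y\in\Omega^\NN$ whose letters have pairwise distinct first coordinates. Its orbit $O$ is its tail equivalence class, and its isotropy group is trivial. Represent $\CO_{\max}$ on $\ell^2(O)\cong\ell^2(\Omega)\otimes\ell^2(O)$, letting $D_{\max}$ act by $\rho\otimes1$ and $v_\omega$ by prefixing $\omega$. The vector $\delta_y$ is cyclic, and its state extends evaluation at $y$. By Proposition \ref{prop:facts}(iii), this representation is $\lambda_y$, and its image is $\Cess(G,\Sigma)$.

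The representation factors through $\CO$ and is faithful on $D$. It admits a gauge action, because the lag between $y$ and a point of $O$ is well defined. No non-zero element of $D$ acts compactly on $\ell^2(\Omega)\otimes D$, so $\CO$ is also the Cuntz--Pimsner algebra of this correspondence. The gauge-invariant uniqueness theorem \cite[Theorem 6.4]{Ka} now yields $\Cess(G,\Sigma)\cong\CO$.
\end{proof}

\section{Applications to Cartan pairs, essential algebras and the UCT}\label{sec:apps}

\subsection{Simple Cartan pairs}\label{sec:apps-cartan}
We first put an arbitrary algebra into the form required by Theorem \ref{thm:B}.

\begin{lemma}\label{lem:reduction}
Let $A$ be separable, and let $C$ be the unitization of $A'\coloneqq C_0(\RR)\otimes A\otimes\CK$, with character $\chi\colon C\to\CC$. Then $C$ is MF, and it is generated by two unitaries $u_3,u_4$ with $\chi(u_3)=\chi(u_4)=1$.
\end{lemma}

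\begin{proof}
Suspensions are quasidiagonal \cite{Vo}, so $C$ is MF. Separable stable $C^*$-algebras are singly generated \cite{OZ}, so $A'$ is generated by two self-adjoint contractions $h_3,h_4$. Put $u_j=\exp(ih_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $C$ and $u$ from Lemma \ref{lem:reduction}. Apply Theorem \ref{thm:monomial} to $(C,u)$ to get $(w_{1,n})_n$, and to $(\CC,1)$ to get $(w_{0,n})_n$. In the notation of Section \ref{sec:groupoids}, $T_1=T(u)$ and $T_0=T(1)$, and the map $T_1\to T_0$ is ${\rm id}\otimes\chi$. It commutes with the surjections onto $\Cred(\FF_4)$. By Proposition \ref{prop:ideal}, its kernel is
\[
J=\ker\big(\CK(L)\otimes C\to\CK(L)\big)=\CK(L)\otimes A' .
\]
By stability and Bott periodicity, $C_0(\RR)\otimes J$ is $KK$-equivalent to $A$.

Propositions \ref{prop:cancel} and \ref{prop:minimal} now give a minimal, topologically principal, Hausdorff $(G,\Sigma)$, whose maximal algebra is $KK$-contractible and whose essential algebra is $E$-equivalent to $A$. By Proposition \ref{prop:facts}, the latter equals $\Cred(G,\Sigma)$, is simple, and has $C_0(G^{(0)})$ as a Cartan subalgebra. The assembly map is zero because it factors as in \eqref{eq:assembly}.
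\end{proof}

\begin{remark}
If $A$ satisfies the UCT then no twist is needed. By \cite{BC} and \cite{DJPP} there are permutation representations $w_{0,n}$ of $\FF_4$, with girth tending to infinity, such that $T_0=\CC\oplus\Cred(\FF_4)$. Let $w_{1,n}$ be their products with the action on two points in which every $s_i$ acts non-trivially. Then $T_1=\CC^2\oplus\Cred(\FF_4)$ and $J=\CC$. By \cite{RS} there is a space $W$ such that $C_0(\RR\times W)$ is $KK$-equivalent to $A$. Now apply Proposition \ref{prop:minimal} to $H\times W$.
\end{remark}

\subsection{Amenable non-Hausdorff groupoids}\label{sec:apps-ess}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\Gamma=\ZZ/2$. Let every $w_{0,n}$ be the trivial representation and every $w_{1,n}$ the regular one, so that $J=\CC$. Let $H$ be the untwisted groupoid given by Proposition \ref{prop:cancel}. Choose a non-empty space $W$ such that $C_0(\RR\times W)$ is $KK$-equivalent to $A$. Replacing $H$ by $H\times W$ tensors its maximal and essential algebras with $C_0(W)$.

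Proposition \ref{prop:minimal} then gives a minimal, topologically principal $G$ such that $\Cmax(G)$ is nuclear and $KK$-contractible. Its quotient $\Cess(G)$ is nuclear and $E$-equivalent to $C_0(\RR\times W)$, and hence $KK$-equivalent to $A$. Since $\Cred(G)$ is nuclear too, $G$ is amenable and $\Cmax(G)=\Cred(G)$, see \cite{BGHL}.
\end{proof}

\subsection{Fell bundles over type I algebras}\label{sec:apps-typeI}
Over a matrix algebra every unitary is a normalizer. So with type I fibers we can do without Theorem \ref{thm:B}, and thereby keep nuclearity. The algebras obtained in this way are not simple.

\begin{proof}[Proof of Proposition \ref{prop:E}]
Let $A$ be nuclear, and take $C$, $u_3$ and $u_4$ from Lemma \ref{lem:reduction}. Lifting $u_3,u_4$ to unitary matrices gives finite dimensional representations $w_{1,n}$ of $\Gamma=\FF_2$ with $T_1=C$. Let $w_{0,n}$ be trivial, so that $T_0=\CC$ and $J=A'$. Define $w$ and $I$ as in the proof of Proposition \ref{prop:cancel}. Then $B\coloneqq C_0(W_0)+I$ is of type I, and $I$ is an essential ideal of $B$. The spaces $B_g=Bw(g)$ and $B_0=I$ form a Fell bundle $\CB$ of $\Gamma\sqcup\{0\}$. Let $D$ be their closed span in the multiplier algebra of $I$.

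Cutting down the weak conditional expectation $\Cred(\CB)\to B^{**}$ by the unit of $I^{**}$ gives the canonical $*$-homomorphism onto $D$. Hence $D=\Cess(\CB)=C^*_{{\rm red},D_0}(\CB)$ in the notation of \cite{M}, where $D_0={\rm Prim}(B/I)$. The last paragraph of the proof of Proposition \ref{prop:cancel} computes $D/I$ without using that $w$ is monomial. It shows that $D$ is an iterated extension of nuclear algebras, and that $D$ is $E$-equivalent to $C_0(\RR)\otimes A'$. So $D$ is nuclear and $KK$-equivalent to $A$.
\end{proof}

Theorem \ref{thm:A} gives simple models that are not nuclear, and Proposition \ref{prop:E} gives nuclear models that are not simple. For Hausdorff groupoids, having both at once would solve the UCT problem, by \cite{BL}. That argument does not apply to essential algebras, which leaves the following.

\begin{question}
Is every Kirchberg algebra the essential $C^*$-algebra of a twisted, possibly non-Hausdorff, \'etale groupoid?
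\end{question}

\end{document}
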